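\documentclass[reqno]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Minimality of the $(1,2)$ Schoen--Wolfson cone]{Minimality of the $(1,2)$ Schoen--Wolfson cone among Lagrangian currents}
\author{Claude}
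\date{Autonomous unpublished manuscript}

\subjclass[2020]{49Q05; 49Q15; 53D12}
\keywords{Lagrangian Plateau problem; Schoen--Wolfson cones; Integral currents; Hamiltonian stationary surfaces}

\begin{abstract}
We study the Plateau problem for Lagrangian surfaces in $\CC^2$. Schoen and Wolfson conjectured that the cone
\[
C_{1,2}=\{(\sqrt2\, re^{i\theta},\, re^{-2i\theta});\ r\geq 0,\ \theta\in\RR\}
\]
is area minimizing, and Gaia, Li and Orriols recently proved this for competitors of disk type. We remove all restrictions on the topology: $C_{1,2}$ is the unique mass minimizer for its boundary among Lagrangian integral currents, and in particular among oriented Lagrangian surfaces of arbitrary genus. It follows that $C_{1,2}\times\RR^{n-2}$ is minimizing in $\CC^n$ for every $n$. The cone has no calibration. We use instead a sharp lower bound, valid without boundary conditions, for the mass of a Lagrangian current which projects with degree one onto a disk.
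\end{abstract}
\maketitle

\section{Introduction}

Let $\omega$ be the standard symplectic form of $\CC^n$. We call an integral $n$-current $T$ in $\CC^n$ \emph{Lagrangian} if $\omega$ vanishes on its tangent plane at $\|T\|$-almost every point. As in \cite{Federer}, integral currents have compact support, and $\Mass$ denotes the mass. We are interested in the Lagrangian Plateau problem
\begin{equation}\label{plateau}
\min\{\Mass(T);\ T \text{ is a Lagrangian integral current},\ \partial T=\Gamma\},
\end{equation}
where $\Gamma$ is a given cycle. For $n=2$, any Lipschitz map $F$ from a compact oriented surface to $\CC^2$ with $F^*\omega=0$ defines a Lagrangian integral current, whose mass is at most the area of $F$.

Schoen and Wolfson \cite{SW} developed the existence and regularity theory for area minimizing Lagrangian maps from surfaces. They found that minimizers may have isolated singularities modelled, up to unitary maps, on the cones
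\[
C_{p,q}=\{(\sqrt q\, re^{ip\theta},\,\sqrt p\, re^{-iq\theta});\ r\geq0,\ \theta\in\RR\},
\]
where $p<q$ are coprime positive integers. These singularities are the obstruction to constructing special Lagrangian surfaces by minimization, and they do occur in K3 surfaces \cite{Wolfson}. It is proved in \cite[Section 7]{SW} that $C_{p,q}$ is stable exactly when $q=p+1$ and, by an indirect argument, that at least one of the stable cones minimizes area among Lagrangian disks. Schoen and Wolfson conjectured that $C_{1,2}$ is area minimizing and that the other cones are not; see \cite[Sections 1 and 5]{LeeWang}. For disks the matter was settled very recently by Gaia, Li and Orriols \cite{GLO}.

\begin{theoremA}[Disk competitors]
The cone $C_{p,q}$ minimizes area among the Lagrangian disks which span its boundary with degree one if and only if $q=p+1$.
\end{theoremA}

Theorem A does not exclude that the area can be lowered by adding handles, as often happens in the classical Plateau problem. It therefore leaves open whether $C_{1,2}$ solves \eqref{plateau}. This is the relevant question when one minimizes in a homology class with no bound on the genus, for instance in the theory of minimizing Legendrian currents \cite{Orriols}.

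\begin{remark}\label{obstructions}
Two results of Schoen and Wolfson show that the answer is sensitive to the class of competitors. First, no cone $C_{p,q}$ minimizes among non-orientable Lagrangian surfaces \cite[Proposition 7.8]{SW}. Second, all multiple covers of $C_{p,q}$ are unstable \cite[Proposition 7.5]{SW}. In particular no closed $2$-form can be at most one on all Lagrangian planes and equal to one along $C_{1,2}$, since it would also calibrate the multiple covers. Thus the usual tool for dealing with competitors of unknown topology is not available.
\end{remark}

Here we prove that $C_{1,2}$ does solve \eqref{plateau}. By scaling it is enough to consider the piece
\[
C=\left\{\left(re^{i\theta},\,\tfrac{1}{\sqrt2}\,re^{-2i\theta}\right);\ 0\leq r\leq 1,\ \theta\in\RR\right\},
\]
regarded as a current oriented by the first coordinate. Its mass is $3\pi/\sqrt2$.

\begin{theorem}\label{thm:cone}
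Let $T$ be a Lagrangian integral current in $\CC^2$ with $\partial T=\partial C$. Then $\Mass(T)\geq\Mass(C)$, and equality holds only if $T=C$.
\end{theorem}

Neither regularity nor exactness of $T$ is assumed. As far as we know, the result is new already for surfaces of genus one. Since the class of currents is closed under slicing, we also obtain minimizers in every dimension.

\begin{corollary}\label{cor:product}
Let $n\geq3$ and let $Q\subset\RR^{n-2}\subset\CC^{n-2}$ be a cube. Then $C\times\cur{Q}$ has least mass among the Lagrangian integral currents in $\CC^n$ with the same boundary.
\end{corollary}

Theorem \ref{thm:cone} is deduced from an inequality in which no boundary values are prescribed. We denote by $(z_1,z_2)$ the coordinates of $\CC^2$.

\begin{theorem}\label{thm:inequality}
Let $D\subset\CC$ be an open disk and let $T$ be a Lagrangian integral current in $\CC^2$ such that
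\begin{equation}\label{degreeone}
\operatorname{spt}\partial T\cap(D\times\CC)=\emptyset \quad\text{and}\quad \big((z_1)_\#T\big)\res D=\cur{D}.
\end{equation}
Then $T_D=T\res(D\times\CC)$ satisfies
\begin{equation}\label{maininequality}
\Mass(T_D)+\frac16\,\big|T_D(dz_1\wedge dz_2)\big|\ \geq\ \frac{3}{\sqrt2}\,|D|.
\end{equation}
\end{theorem}

The constant $3/\sqrt2$ is attained by $C$. We do not claim that $1/6$ is optimal, but the plane $z_2=\bar z_1$, for which $\Mass(T_D)=2|D|$, shows that the second term is needed. The cones $C_{p,p+1}$ with $p\geq2$ do not satisfy \eqref{degreeone} and are not treated in this paper.

Our approach resembles the method used by Moreira dos Santos and Pacella \cite{MP} to estimate Morse indices for H\'enon type equations. They apply the polar changes of variables $T_{\kappa,m}(s,\sigma)=(s^\kappa,\sigma/m)$ to functions which are not radial. This gives a one-sided comparison of energies which is exact in the symmetric case, and multiplication of the angle gives additional, mutually orthogonal, test directions. Up to a conjugation and a constant factor, $C$ is the graph of the angle doubling map $T_{1,2}^{-1}$, and both devices have analogues here. A polar change of variables bounds the mass of an arbitrary competitor from below by integrals over closed curves, with equality for $C$; see Lemma \ref{lemma:slicing}. After the angular variable has been rescaled these become Dirichlet integrals, and we estimate them by using the doubled angle as an extra orthogonal direction; see Lemma \ref{lemma:fourier}.

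That estimate combines Hurwitz's proof of the isoperimetric inequality \cite{Hurwitz} with a trace argument in the manner of Ky Fan \cite{Fan}. For maps with prescribed Jacobian, isoperimetric estimates on concentric circles appear in \cite{GKL}. For the Dirichlet energy of the angle doubling map, Bevan \cite{Bevan} showed that the difficulty lies in the first Fourier mode, and the same mode is the obstacle here. The new ingredient which overcomes it is to let the centre of the polar coordinates move with the radius, with a velocity determined by the competitor. This is a dynamic counterpart of the balancing arguments of spectral geometry; cf. \cite{Hersch}.

The plan is the following. Section \ref{sec:preliminary} contains the change of variables and the Fourier estimates. In Section \ref{sec:inequality} we prove a sharp inequality for closed curves and derive Theorem \ref{thm:inequality} from it. In Section \ref{sec:plateau} we analyse the case of equality and prove Theorem \ref{thm:cone} and Corollary \ref{cor:product}.

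\section{Preliminary results}\label{sec:preliminary}

\subsection{Polar coordinates with a moving centre}
Throughout the paper we write
\[
x=z_1,\qquad u=\bar z_2,\qquad \Upsilon=-i\,d\bar x\wedge du=-i\,\overline{dz_1\wedge dz_2},\qquad c=\frac{3}{\sqrt2}.
\]
If $dA$ is the area form of $\CC$, then $\omega=x^*dA-u^*dA$. The cone $C$ is the graph of $u_0(re^{i\theta})=re^{2i\theta}/\sqrt2$ over the unit disk. We denote by $B(a,r)$ the open disk in $\CC$ with centre $a$ and radius $r$.

\begin{lemma}\label{lemma:plane}
Let $(\nu,\tau)$ be an orthonormal basis of a Lagrangian plane and let $\phi=\Upsilon(\nu,\tau)$. Then $|\phi|=1$ and
\[
dx(\nu)=-i\bar\phi\,du(\tau),\qquad du(\nu)=-i\phi\,dx(\tau).
\]
\end{lemma}
\begin{proof}
In the coordinates $(z_1,z_2)$ the matrix with columns $\nu,\tau$ is unitary, with determinant $-i\bar\phi$. Hence $|\phi|=1$ and $(\nu_1,\nu_2)=-i\bar\phi\,(\bar\tau_2,-\bar\tau_1)$.
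\end{proof}

We shall use two complex parameters $\ell$ and $b$, always subject to
\begin{equation}\label{parameters}
|\ell|\leq\tfrac16,\qquad |b|\leq\tfrac14 .
\end{equation}
For $g\in\CC$ let $N_\ell(g)$ be the unique number $N\geq0$ such that $|g-N\ell|=N$. The function $N_\ell$ is positively homogeneous of degree one, and
\begin{equation}\label{gauge}
\tfrac56N_\ell(g)\leq|g|\leq\tfrac76N_\ell(g),\qquad \re(\bar\phi g)\leq\big(1+\re(\bar\ell\phi)\big)N_\ell(g)\quad\text{if } |\phi|=1 .
\end{equation}
These inequalities follow by writing $g=(g-N\ell)+N\ell$. We also set
\[
w_b(\theta)=1+\re(\bar b e^{i\theta})\geq\tfrac34 .
\]

Consider the cylinder $\mathcal Z=\{(x,u);\ x=e^{i\theta}\}$ and, on it, the complex $1$-form $g=-ie^{-i\theta}du$. We say that an integral $1$-cycle $\Gamma$ supported in $\mathcal Z$ is \emph{admissible} if
\begin{equation}\label{admissible}
\Gamma(d\theta)=2\pi\qquad\text{and}\qquad\Gamma\big(\im(\bar u\,du)\big)=2\pi .
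\end{equation}
If $\tau$ is the unit tangent of $\Gamma$, we define
\[
\mathcal I_{\ell,b}(\Gamma)=\frac1{2\pi}\int\frac{w_b(\theta)}{N_\ell(g(\tau))}\,d\|\Gamma\|\in(0,+\infty],\qquad
m_k(\Gamma)=\frac1{2\pi}\,\Gamma\big(-ie^{-ik\theta}du\big),
\]
for $k=1,2$. The same formulas are used for parametrized closed curves.

Now let $T$ and $D$ be as in Theorem \ref{thm:inequality}, and let $\phi=\Upsilon(\vec T)$. For Borel sets $E\subset D$ we put
\[
\mu(E)=\|T\|(E\times\CC),\qquad Z(E)=\int_{E\times\CC}\phi\,d\|T\|,\qquad \mu_\ell(E)=\mu(E)+\re\big(\bar\ell Z(E)\big).
\]
Since $|\phi|=1$, each $\mu_\ell$ is a nonnegative measure. For a disk $B=B(a,r)\subset D$ we put
\[
m_1(B)=\frac{Z(B)}{2\pi r^2},\qquad m_2(B)=\frac1{\pi r^3}\int_{B\times\CC}\overline{(x-a)}\,\phi\,d\|T\| .
\]
Given such a disk and given $b$, we introduce the disks
\begin{equation}\label{disks}
B_s=B(a_s,s),\qquad a_s=a-(r-s)b,\qquad 0<s<r .
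\end{equation}
They are nested, their closures lie in $B$, and their union is $B$. We denote by $\Gamma_s$ the image of $\partial\big(T\res(B_s\times\CC)\big)$ under the map $(x,u)\mapsto\big((x-a_s)/s,\,u/s\big)$.

\begin{lemma}\label{lemma:slicing}
The following statements hold.
\begin{enumerate}[i)]
\item For almost every $s\in(0,r)$ the cycle $\Gamma_s$ is admissible and $m_k(\Gamma_s)=m_k(B_s)$, $k=1,2$.
\item For every $t\in(0,r)$,
\[
\mu_\ell(B\setminus B_t)\geq\int_t^r2\pi s\,\mathcal I_{\ell,b}(\Gamma_s)\,ds .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Define $a_s$ by \eqref{disks} for all $s\geq0$. Since $|b|<1$, the formula
\[
x=a_\varrho+\varrho e^{i\theta}
\]
defines smooth coordinates $(\varrho,\theta)$ on $\CC\setminus\{a_0\}$. The function $\varrho$ is Lipschitz and $\{\varrho<s\}=B_s$. Differentiating, we find
\begin{equation}\label{drho}
\re(e^{-i\theta}dx)=w_b(\theta)\,d\varrho .
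\end{equation}
We regard $\varrho$ as a function on $\CC^2$ and use the slicing theory of \cite[4.2.1 and 4.3]{Federer} and \cite[\S28]{Simon}. For almost every $s\in(0,r)$ the current $T_s=T\res\{\varrho<s\}$ is integral, and $\partial T_s$ is the slice of $T$ by $\{\varrho=s\}$. At almost every point of this slice the tangential gradient $\nabla^T\varrho$ is nonzero, and the unit tangent $\tau$ satisfies $\vec T=\nu\wedge\tau$ with $\nu=\nabla^T\varrho/|\nabla^T\varrho|$.

i) By \eqref{degreeone} and the Lagrangian condition, $T_s(u^*dA)=T_s(x^*dA)=\pi s^2$. Stokes' theorem then gives \eqref{admissible}. It also gives $m_k(\Gamma_s)=m_k(B_s)$, because
\[
d\big(-i\,\overline{(x-a_s)}^{\,k}du\big)=k\,\overline{(x-a_s)}^{\,k-1}\,\Upsilon .
\]

ii) Evaluating \eqref{drho} on $\nu$ and using Lemma \ref{lemma:plane}, we obtain
\begin{equation}\label{gradient}
w_b(\theta)\,|\nabla^T\varrho|=\re\big(\bar\phi\,g(\tau)\big),\qquad g(\tau)=-ie^{-i\theta}du(\tau).
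\end{equation}
By \eqref{gauge} this implies
\[
\frac{1+\re(\bar\ell\phi)}{|\nabla^T\varrho|}\geq\frac{w_b(\theta)}{N_\ell(g(\tau))},
\]
and the assertion follows from the coarea formula.
\end{proof}

\subsection{Doubling the angle}
For a $2\pi$-periodic function $v$ of a real variable $\sigma$, we denote by $\av{v}$ its mean value and by $v_j$ its Fourier coefficients.

\begin{lemma}\label{lemma:fourier}
Let $\theta-\sigma$ and $u$ be $2\pi$-periodic functions of class $H^1$, real and complex valued respectively, with $\av{\im(\bar uu')}=1$. Set
\[
x=e^{i\theta},\qquad I=\av{|u'|^2},\qquad V=\av{(\theta'-1)^2},\qquad m_k=\av{-iu'\bar x^k}.
\]
Then
\begin{enumerate}[i)]
\item $2|\av{x}|^2\leq V$;
\item $I-2+V\geq-|m_1|$;
\item $I-2+4V\geq2-\sqrt{\frac43+8|m_1|^2+2|m_2|^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\sum|x_j|^2=\sum j|x_j|^2=1$ and $\sum j^2|x_j|^2=1+V$. Hence $\sum(j-1)(j-2)|x_j|^2=V$. All terms of this sum are nonnegative, and the one with $j=0$ gives i).

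Next consider the Hermitian form $[v,y]=\av{-iv'\bar y}=\sum jv_j\bar y_j$. Let $\mathbf v=(v^1,\dots,v^k)$ be a periodic $H^1$ function with values in $\CC^k$, and let $M$ be the matrix with entries $[v^\alpha,v^\beta]$. By the Gram--Schmidt process there is a unitary change of coordinates in $\CC^k$ after which the new components satisfy $\tilde v^\alpha_j=0$ for $1\leq j<\alpha$. The new matrix $\tilde M$ has the same eigenvalues as $M$. Since $j^2\geq\alpha j$ when $j\leq0$ or $j\geq\alpha$, we get
\begin{equation}\label{trace}
\av{|\mathbf v'|^2}\geq\sum_{\alpha=1}^k\alpha\,\tilde M_{\alpha\alpha}.
\end{equation}
Each $\tilde M_{\alpha\alpha}$ lies between the extreme eigenvalues $\lambda_{\min}$ and $\lambda_{\max}$ of $M$.

For $\mathbf v=(x,u)$ the eigenvalues are $1\pm|m_1|$. Then \eqref{trace} yields $1+V+I\geq\tr M+\lambda_{\min}=3-|m_1|$, which is ii).

For iii) we add the function $x^2=e^{2i\theta}$. Whatever $\theta$ is, we have $[x^2,x]=2\av{\theta'e^{i\theta}}=0$ and $[x^2,x^2]=2$. Thus, for $\mathbf v=(\sqrt2\,x,\ x^2/\sqrt2,\ u)$,
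\[
M=\begin{pmatrix}2&0&\sqrt2\,\bar m_1\\ 0&1&\bar m_2/\sqrt2\\ \sqrt2\,m_1&m_2/\sqrt2&1\end{pmatrix},
\]
and \eqref{trace} yields
\[
4(1+V)+I\geq2\tr M-\tilde M_{11}+\tilde M_{33}\geq8-(\lambda_{\max}-\lambda_{\min}).
\]
Finally, $(\lambda_{\max}-\lambda_{\min})^2\leq2\tr\big[(M-\frac43\mathrm{Id})^2\big]=\frac43+8|m_1|^2+2|m_2|^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:inequality}}\label{sec:inequality}

The proof rests on the following inequality for cycles. It prescribes the velocity $b$ of the centre in terms of $\ell$ and $m_2$.

\begin{proposition}\label{prop:cycles}
There is an absolute constant $c_0>0$ with the following property. Let $\Gamma$ be an admissible cycle, $m_k=m_k(\Gamma)$ and $|\ell|\leq\frac16$. Assume that one of these conditions holds:
\begin{enumerate}[(A)]
\item $b=\frac32\ell\,\bar\xi$ for some $\xi\in\CC$ with $|\xi|=1$ and $\re(\bar\xi m_2)>1$;
\item $b=0$ and $|m_2|^2<1.001$.
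\end{enumerate}
Then
\begin{equation}\label{cycleinequality}
\mathcal I_{\ell,b}(\Gamma)\geq c+c_0|\ell|^2-2\eta,\qquad\text{where}\quad\eta=\tfrac16|m_1|-\re(\bar\ell m_1)\geq0 .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\mathcal I=\mathcal I_{\ell,b}(\Gamma)$ is finite. We write $\lambda=|\ell|$ and $w=w_b$.

\medbreak
\noindent\emph{Step 1. Reduction to one curve.}
By \cite[4.2.25]{Federer}, $\Gamma$ is a finite or countable sum of closed Lipschitz curves whose lengths add up to $\Mass(\Gamma)$. Hence $\mathcal I$ is additive along this sum. If the sum is infinite, we discard a tail of small total length, whose curves all have degree zero over the unit circle. We then restore the second condition in \eqref{admissible} by adding a small, suitably oriented, circle in a plane $\{x=\mathrm{const}\}$. This changes $\mathcal I$, $m_1$ and $m_2$ by arbitrarily small amounts. Since (A) and (B) are open conditions on $m_2$, it suffices to treat finitely many curves.

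One of these curves has nonzero degree, so it meets every plane $\{x=e^{i\theta}\}$. We translate each of the others in the variable $u$ until it meets this one. This affects neither \eqref{admissible} nor $\mathcal I$, $m_1$, $m_2$. The curves can now be traversed as a single closed Lipschitz curve.

\medbreak
\noindent\emph{Step 2. A new angular variable.}
Since $\mathcal I<\infty$, we have $N_\ell(g(\tau))>0$ almost everywhere with respect to arclength. We reparametrize the curve by $\sigma\in[0,2\pi]$, with $d\sigma$ proportional to $N_\ell(g(\tau))$ times arclength. The resulting curve $(x,u)=(e^{i\theta},u)$ is absolutely continuous, and the function $g=-iu'\bar x$ satisfies $N_\ell(g)=L$ almost everywhere, for a constant $L>0$. By homogeneity,
\[
L\,\mathcal I=\av{w\,(|g|^2+\theta'^2)} .
\]
In particular the curve is of class $H^1$ and Lemma \ref{lemma:fourier} applies. We use its notation.

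The relation $|g-L\ell|=L$ reads
\[
|g|^2=K+2L\re(\bar\ell g),\qquad K=(1-\lambda^2)L^2 .
\]
Note that $\av{g}=m_1$, $\av{g\bar x}=m_2$ and $\av{gx}=0$. Setting $\chi=\re(\bar b\av{x})$, so that $\av{w}=1+\chi$, we obtain
\begin{equation}\label{energy}
I=K+2L\re(\bar\ell m_1),\qquad \av{w|g|^2}=I+K\chi+L\re(\bar\ell b\,m_2).
\end{equation}
Moreover $\av{w\theta'}=1$, whence $\av{w\theta'^2}=1-\chi+\av{w(\theta'-1)^2}$. Therefore
\[
L\,\mathcal I=I+1+\av{w(\theta'-1)^2}+(K-1)\chi+L\re(\bar\ell b\,m_2).
\]
Let $R=4L(\mathcal I-c+2\eta)$. We must show that $R\geq4c_0\lambda^2L$. We split $4I=3I+I$ and use $3I=3(1-\lambda^2)L^2+L|m_1|-6L\eta$, which follows from \eqref{energy}. Since $4c=6\sqrt2$, the result is the identity
\begin{equation}\label{identity}
\begin{split}
R={}&3(L-\sqrt2)^2-3\lambda^2L^2+L|m_1|+4L\re(\bar\ell b\,m_2)\\
&+4\av{w(\theta'-1)^2}+\big[I-2+2L\eta+4(K-1)\chi\big].
\end{split}
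\end{equation}

\medbreak
\noindent\emph{Step 3. A lower bound for $R$.}
We claim that the square bracket in \eqref{identity} is at least $-V-|m_1|-4|\chi|$. If $K\leq2$, this follows from $|K-1|\leq1$ and Lemma \ref{lemma:fourier} ii). If $K>2$, we use $I+2L\eta=K+\frac13L|m_1|\geq K$ and $|\chi|\leq|b|\leq\frac14$, and find that the bracket is at least
\[
(K-2)(1-4|\chi|)-4|\chi|\geq-4|\chi| .
\]
This proves the claim. We also have $4\av{w(\theta'-1)^2}\geq3V$ and, by Lemma \ref{lemma:fourier} i), $4|\chi|\leq4|b|\sqrt{V/2}\leq2V+|b|^2$. Hence
\begin{equation}\label{lowerbound}
R\geq3(L-\sqrt2)^2-3\lambda^2L^2+(L-1)|m_1|+4L\re(\bar\ell b\,m_2)-|b|^2 .
\end{equation}

\medbreak
\noindent\emph{Step 4. Conclusion.}
Under either assumption, $\re(\bar\ell b\,m_2)\geq0$. We distinguish four cases.

\smallskip
\noindent a) Let $L\leq1$. By \eqref{gauge} we have $|m_1|\leq\frac76L$, so $(1-L)|m_1|\leq\frac7{24}$. Since $3(\sqrt2-1)^2>\frac12$, inequality \eqref{lowerbound} gives
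\[
R\geq\tfrac12-\tfrac1{12}-\tfrac7{24}-\tfrac1{16}=\tfrac1{16}\geq\lambda^2L .
\]

\noindent b) Let $L\geq1$ and assume (A). Then $|b|^2=\frac94\lambda^2$ and $\re(\bar\ell b\,m_2)\geq\frac32\lambda^2$. Put $t=L-\sqrt2$. From \eqref{lowerbound} and $3\geq108\lambda^2$ we get
\[
\begin{split}
R&\geq\lambda^2\big(108t^2-3L^2+6L-\tfrac94\big)\\
&=\lambda^2\big(105t^2-6(\sqrt2-1)t+6\sqrt2-\tfrac{33}4\big)\geq\lambda^2\big(105t^2-\tfrac52|t|+\tfrac15\big).
\end{split}
\]
The last factor is positive for every $t$, because $\frac{25}4<84$.

\smallskip
\noindent c) Let $L\geq1$, $|m_1|\geq\frac12$, and assume (B). From \eqref{lowerbound} and $6\sqrt2-\frac12<8$ we get
\[
R\geq3(L-\sqrt2)^2-\tfrac1{12}L^2+\tfrac12(L-1)\geq\tfrac{35}{12}L^2-8L+\tfrac{11}2 .
\]
The discriminant of the last polynomial is $-\frac16$.

\smallskip
\noindent d) Let $L\geq1$, $|m_1|\leq\frac12$, and assume (B). Now $w=1$, $\chi=0$ and $\frac43+2|m_2|^2<3.34$. By \eqref{identity} and Lemma \ref{lemma:fourier} iii),
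\[
R\geq3(L-\sqrt2)^2-\tfrac1{12}L^2+f(|m_1|),\qquad f(y)=2+y-\sqrt{3.34+8y^2}.
\]
The function $f$ is concave. It exceeds $0.172$ at $y=0$ and at $y=\frac12$, since $1.828^2>3.34$ and $2.328^2>5.34$. Completing the square, we obtain
\[
R\geq\tfrac{35}{12}\big(L-\tfrac{36}{35}\sqrt2\big)^2+0.172-\tfrac6{35},
\]
and $\frac6{35}<0.1715$.

\smallskip
In each of the cases b), c), d) we have found $R\geq\lambda^2P(L)$, where $P$ is a fixed positive continuous function of quadratic growth. Hence $P(L)/L$ is bounded below on $[1,\infty)$ by a positive constant, and \eqref{cycleinequality} follows.
\end{proof}

\begin{remark}
Integer multiplicity and degree one are used in Step 1, to replace $\Gamma$ by one curve which winds once around the cylinder. By Remark \ref{obstructions}, some use of this kind cannot be avoided. The topology of $T$ plays no role.
\end{remark}

Let again $T$ and $D$ be as in Theorem \ref{thm:inequality}. For $\varepsilon\geq0$ and for an open disk $B\subset D$, possibly empty, we set
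\[
\Phi_\varepsilon(B)=\mu(B)+\tfrac16\sqrt{|Z(B)|^2+\varepsilon^2}
=\max_{|\ell|\leq1/6}\Big\{\mu_\ell(B)+\varepsilon\sqrt{\tfrac1{36}-|\ell|^2}\Big\}.
\]
Then \eqref{maininequality} says that $\Phi_0(D)\geq c|D|$. Since the measures $\mu_\ell$ are nonnegative and the disks are open, $\Phi_\varepsilon(B(a,r))$ is lower semicontinuous in $(a,r)$.

\begin{lemma}\label{lemma:shrink}
Let $B=B(a,r)\subset D$ with $r>0$. Suppose that $\varepsilon>0$, or that $\varepsilon=0$ and $Z(B)\neq0$, and set
\[
\ell=\frac{Z(B)}{6\sqrt{|Z(B)|^2+\varepsilon^2}} .
\]
Then there is $b$, with $|b|\leq\frac32|\ell|$, such that the disks \eqref{disks} satisfy
\[
\liminf_{s\uparrow r}\frac{\Phi_\varepsilon(B)-\Phi_\varepsilon(B_s)}{|B\setminus B_s|}\geq c+c_0|\ell|^2-\frac{\varepsilon}{6|B|}.
\]
\end{lemma}
\begin{proof}
If $|m_2(B)|>1$ we take $b=\frac32\ell\,\bar\xi$ with $\xi=m_2(B)/|m_2(B)|$. Otherwise we take $b=0$. As $s\uparrow r$ the disks $B_s$ increase to $B$, so $m_k(B_s)\to m_k(B)$ by dominated convergence. By Lemma \ref{lemma:slicing} i), Proposition \ref{prop:cycles} applies to $\Gamma_s$, with these fixed $\ell$ and $b$, for almost every $s$ close to $r$. The corresponding values of $\eta$ converge to
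\[
\frac1{12|B|}\left(|Z(B)|-\frac{|Z(B)|^2}{\sqrt{|Z(B)|^2+\varepsilon^2}}\right)\leq\frac{\varepsilon}{12|B|}.
\]
Hence Lemma \ref{lemma:slicing} ii) gives
\begin{equation}\label{rate}
\liminf_{s\uparrow r}\frac{\mu_\ell(B\setminus B_s)}{|B\setminus B_s|}\geq c+c_0|\ell|^2-\frac{\varepsilon}{6|B|}.
\end{equation}
Let $\ell_s$ be defined like $\ell$, with $B_s$ in place of $B$. It is the gradient at $Z(B_s)$ of the convex function $Z\mapsto\frac16\sqrt{|Z|^2+\varepsilon^2}$, and $\ell_s\to\ell$. Using convexity, and then $1+\re(\bar\ell\phi)\geq\frac56$, we get
\[
\Phi_\varepsilon(B)-\Phi_\varepsilon(B_s)\geq\mu_{\ell_s}(B\setminus B_s)\geq\big(1-\tfrac65|\ell_s-\ell|\big)\,\mu_\ell(B\setminus B_s).
\]
Together with \eqref{rate} this proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:inequality}}]
Suppose that $\Phi_0(D)<c|D|$. Choose $c'\in(0,c)$ and $\delta>0$ such that $\Phi_0(D)\leq c'|D|-2\delta$, and let $0<\varepsilon<\delta$. By lower semicontinuity, the function $\Phi_\varepsilon(B)-c'|B|$ attains its minimum among the open disks $B\subset D$, the empty one included. The minimum is at most $-\delta$, so a minimizing disk $B$ satisfies $|B|\geq\delta/c$.

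By minimality, the disks given by Lemma \ref{lemma:shrink} satisfy $\Phi_\varepsilon(B)-\Phi_\varepsilon(B_s)\leq c'|B\setminus B_s|$. Therefore
\[
c'\geq c-\frac{\varepsilon}{6|B|}\geq c-\frac{c\,\varepsilon}{6\delta},
\]
which is false for small $\varepsilon$.
\end{proof}

\section{The case of equality: proof of Theorem \ref{thm:cone}}\label{sec:plateau}

In this section $D=B(0,1)$. The term $c_0|\ell|^2$ in Lemma \ref{lemma:shrink} has not been needed so far. We now use it to show that, for a minimizer, the centre of the disks does not move.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:cone}}]
${}$

\noindent\emph{Step 1. Minimality.}
The current $x_\#T$ has compact support and boundary $\partial\cur{D}$, so it equals $\cur{D}$ by the constancy theorem. Thus \eqref{degreeone} holds. By Stokes' theorem,
\begin{equation}\label{moments}
T(\Upsilon)=\partial C(-i\bar x\,du)=0,\qquad T(\bar x\,\Upsilon)=\tfrac12\,\partial C(-i\bar x^2du)=\sqrt2\,\pi .
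\end{equation}
Let $M_{\rm out}=\Mass(T)-\mu(D)$. The first identity shows that $|Z(D)|\leq M_{\rm out}$. Hence, by Theorem \ref{thm:inequality},
\[
\Mass(T)\geq\Phi_0(D)+\tfrac56M_{\rm out}\geq c\pi=\Mass(C).
\]
From now on we assume that $\Mass(T)=c\pi$. Then $M_{\rm out}=0$ and $\Phi_0(D)=c\pi$. Note that Theorem \ref{thm:inequality} also gives
\begin{equation}\label{alldisks}
\Phi_0(B)\geq c|B|\qquad\text{for every disk } B\subset D .
\end{equation}

\medbreak
\noindent\emph{Step 2. The mass over concentric disks.}
Fix $t\in(0,1)$. For $\kappa>0$, and a constant $A>0$ to be chosen, we minimize
\[
\Psi(B)=\Phi_{\kappa^2}(B)-(c-A\kappa^2)|B|+\kappa|a|
\]
among the disks $B=B(a,r)\subset D$ with $r\geq t$. Suppose that a minimizer has $r>t$, and let $\ell$ and $B_s$ be given by Lemma \ref{lemma:shrink}. For $t<s<r$ we have $|a_s-a|\leq\frac32|\ell|(r-s)$ and $|B\setminus B_s|\geq2\pi t(r-s)$. Hence
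\[
0\geq\liminf_{s\uparrow r}\frac{\Psi(B)-\Psi(B_s)}{|B\setminus B_s|}\geq A\kappa^2+c_0|\ell|^2-\frac{\kappa^2}{6\pi t^2}-\frac{3\kappa|\ell|}{4\pi t}.
\]
We choose $A$, depending only on $t$ and $c_0$, so large that the right hand side is positive for all $\kappa>0$ and all $\ell$. Then every minimizer has the form $B(a,t)$, and comparison with $D$ yields
\[
\big[\Phi_0(B(a,t))-c\pi t^2\big]+\kappa|a|\leq\big(\tfrac16+\pi A\big)\kappa^2 .
\]
By \eqref{alldisks} both terms on the left are nonnegative. Thus $a\to0$ as $\kappa\to0$, and lower semicontinuity together with \eqref{alldisks} gives $\Phi_0(B(0,t))=c\pi t^2$.

If $Z(B(0,t))$ were nonzero, Lemma \ref{lemma:shrink} with $\varepsilon=0$ and $|\ell|=\frac16$ would produce a smaller disk violating \eqref{alldisks}. Therefore
\begin{equation}\label{concentric}
\mu(B(0,t))=c\pi t^2\qquad\text{for all } t\in(0,1).
\end{equation}

\medbreak
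\noindent\emph{Step 3. The tangent planes.}
By \eqref{concentric} and $M_{\rm out}=0$, the set $\{x=0\}$ is $\|T\|$-negligible and $\int|x|\,d\|T\|=\frac23c\pi=\sqrt2\,\pi$. Comparing with the second identity in \eqref{moments}, we find that $\phi=x/|x|=e^{i\theta}$ almost everywhere. Using \eqref{concentric} again, we get $m_2(B(0,s))=\sqrt2$ for all $s\in(0,1)$.

Consider the cycles $\Gamma_s$ associated with $B=D$ and $b=0$. Write $h=|\nabla^T\varrho|$, $k=d\theta(\tau)$ and $g=g(\tau)$. Then $|g|^2+k^2=1$, and $h=\re(e^{-i\theta}g)$ by \eqref{gradient}. Consequently
\[
\frac1h=\frac h2+\sqrt2\,k+\frac{\big(\im(e^{-i\theta}g)\big)^2+\big(k-h/\sqrt2\big)^2}{h}.
\]
By Lemma \ref{lemma:slicing} i), the integral of $\frac h2+\sqrt2\,k$ with respect to $\|\Gamma_s\|$ equals $2\pi(\frac12\re m_2+\sqrt2)=2\pi c$. On the other hand, by the coarea formula,
\[
\int_0^1s\int\frac1h\,d\|\Gamma_s\|\,ds=\|T\|(\{h>0\})\leq c\pi .
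\]
It follows that $h>0$, $g=he^{i\theta}$ and $k=h/\sqrt2$ at $\|T\|$-almost every point, and so $h=\sqrt{2/3}$. With Lemma \ref{lemma:plane} this gives, in the coordinates $(x,u)$,
\[
\tau=\tfrac{i}{\sqrt3}\big(e^{i\theta},\sqrt2\,e^{2i\theta}\big),\qquad\nu=\tfrac1{\sqrt3}\big(\sqrt2\,e^{i\theta},e^{2i\theta}\big).
\]
Hence the differential of $u-u_0(x)$ vanishes on almost every tangent plane of $T$.

\medbreak
\noindent\emph{Step 4. Identification of $T$.}
The map $G(x,u)=(x,u-u_0(x))$ is bi-Lipschitz, and smooth where $x\neq0$. The integral cycle $S=G_\#(T-C)$ has almost all its tangent planes parallel to the $x$-plane. Write $x=x_1+ix_2$. Given a smooth $2$-form $\alpha$, let $H$ be a smooth function such that $\partial H/\partial x_1$ is the coefficient of $dx_1\wedge dx_2$ in $\alpha$. Then
\[
S(\alpha)=S\big(d(H\,dx_2)\big)=\partial S(H\,dx_2)=0 .
\]
Thus $S=0$, that is, $T=C$.
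\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:product}}]
Let $T$ be a Lagrangian integral current in $\CC^n$ with $\partial T=\partial(C\times\cur{Q})$. Let $f=(\re z_3,\dots,\re z_n)$ and let $\Pi$ be the projection onto the first two complex coordinates. For almost every $y\in Q$ the slice $T_y$ of $T$ by $\{f=y\}$ is an integral $2$-current, and $\partial\,\Pi_\#T_y=\pm\partial C$; see \cite[4.3]{Federer}. Both $\omega$ and $df$ vanish on the tangent planes of $T_y$. Hence so does the pull-back by $\Pi$ of the symplectic form of $\CC^2$, which means that $\Pi_\#T_y$ is Lagrangian. By the coarea inequality and Theorem \ref{thm:cone},
\[
\Mass(T)\geq\int_Q\Mass(T_y)\,dy\geq\int_Q\Mass(\Pi_\#T_y)\,dy\geq|Q|\,\Mass(C)=\Mass(C\times\cur{Q}). \qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bevan} J. Bevan, \emph{On double-covering stationary points of a constrained Dirichlet problem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{31} (2014), 391--411.

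\bibitem{Fan} K. Fan, \emph{On a theorem of Weyl concerning eigenvalues of linear transformations. I}, Proc. Nat. Acad. Sci. U.S.A. \textbf{35} (1949), 652--655.

\bibitem{Federer} H. Federer, \emph{Geometric measure theory}, Springer, New York, 1969.

\bibitem{GLO} F. Gaia, X. Li and G. Orriols, \emph{All stable Schoen--Wolfson cones are minimizing}, preprint, 2026, arXiv:2611.27966.

\bibitem{GKL} A. Guerra, L. Koch and S. Lindberg, \emph{Energy minimisers with prescribed Jacobian}, Arch. Ration. Mech. Anal. \textbf{242} (2021); arXiv:2012.10132.

\bibitem{Hersch} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A1645--A1648.

\bibitem{Hurwitz} A. Hurwitz, \emph{Sur le probl\`eme des isop\'erim\`etres}, C. R. Acad. Sci. Paris \textbf{132} (1901), 401--403.

\bibitem{LeeWang} Y.-I. Lee and M.-T. Wang, \emph{Hamiltonian stationary shrinkers and expanders for Lagrangian mean curvature flows}, J. Differential Geom. \textbf{83} (2009), 27--42; arXiv:0707.0239.

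\bibitem{MP} E. Moreira dos Santos and F. Pacella, \emph{Morse index of radial nodal solutions of H\'enon type equations in dimension two}, Commun. Contemp. Math. \textbf{19} (2017), 1650042.

\bibitem{Orriols} G. Orriols, \emph{Existence and partial regularity of Legendrian area-minimizing currents}, preprint, 2024.

\bibitem{SW} R. Schoen and J. Wolfson, \emph{Minimizing area among Lagrangian surfaces: the mapping problem}, J. Differential Geom. \textbf{58} (2001), 1--86. Statements are numbered as in arXiv:math/0008244.

\bibitem{Simon} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ., vol. 3, Canberra, 1983.

\bibitem{Wolfson} J. Wolfson, \emph{Lagrangian homology classes without regular minimizers}, J. Differential Geom. \textbf{71} (2005), 307--313.

\end{thebibliography}

\end{document}
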